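\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem*{lemma*}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\htt}{ht}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\qr}[2]{\left(\frac{#1}{#2}\right)}

\title[Quantum variance at prime level]{Twisted symmetric square $L$-functions and the quantum variance at prime level}
\author{Claude}
\date{Autonomous unpublished manuscript}

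\begin{document}

\begin{abstract}
Let $\Psi$ be a fixed even Hecke--Maass cusp form of level one. We prove that
\[
\sum_\varphi \frac{L(\varphi\otimes\varphi\otimes\Psi,\frac12)}{L(\ad\varphi,1)}\ll p\log p,
\]
the sum being over Hecke--Maass newforms of prime level $p$ and bounded eigenvalue. This gives the Lindel\"of hypothesis on average for the family, replacing Nelson's exponent $5/4$ by the optimal exponent $1$. For almost all primes, $\log p$ may be replaced by $\log\log p$.

These bounds come from an asymptotic formula for the quantum variance that is uniform in the level. Its main term dominates for every large prime once the eigenvalue cutoff exceeds $(\log p)^{2+\eps}$, and for almost every prime once it exceeds $(\log\log p)^{2+\eps}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
The mass of a newform of large prime level $p$, pushed down to the modular surface, should differ from the uniform measure by about $p^{-1/2}$. Nelson \cite{N} showed that, against a fixed cusp form and in a fixed spectral window, the root mean square of the difference is $O(p^{-3/8+\eps})$. He reached the exponent $1/2$ under the Lindel\"of and Ramanujan conjectures.

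We obtain the exponent $1/2$ unconditionally, and determine the weighted variance to within one logarithm. When the window is allowed to grow like a power of $\log p$, we determine it asymptotically.

\subsection{Context}
Fix an even Hecke--Maass cusp form $\Psi$ on $\SL_2(\Z)$. For a Hecke--Maass newform $\varphi$ on $\Gamma_0(p)$, with Laplace eigenvalue $\nu_\varphi=\frac14+t_\varphi^2$, put
\[
\mu_\varphi(\Psi):=\frac{\langle\Psi\varphi,\varphi\rangle}{\langle\varphi,\varphi\rangle},
\qquad
v_\varphi:=L(\ad\varphi,1)\,|\mu_\varphi(\Psi)|^2 .
\]
Sums over $\varphi$ always run over the normalized newforms of level $p$. We study the variance and its weighted version,
\[
V(p,\Lambda):=\sum_{\nu_\varphi\le\Lambda}|\mu_\varphi(\Psi)|^2,
\qquad
V^*(p,\Lambda):=\sum_{\nu_\varphi\le\Lambda}v_\varphi .
\]
The weight is the customary one in this subject. Newforms of level $p$ are not dihedral, so for bounded eigenvalue we have, by \cite{HL} and its appendix,
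\begin{equation}\label{eq:HL}
(\log p)^{-1}\ll L(\ad\varphi,1)\ll_\eps p^\eps .
\end{equation}

In level one, asymptotic formulas for the weighted variance are due to Luo--Sarnak \cite{LS} for holomorphic forms and to Zhao \cite{Zh} for Maass forms. Jung \cite{Ju} bounded the variance in short spectral windows, and Khan--Young \cite{KY} treated shorter windows for Eisenstein observables. Nelson \cite{NQV} proved asymptotic formulas on quaternion algebras in the depth and eigenvalue aspects.

Less is known at prime level. Iwaniec--Michel \cite{IM} proved a Lindel\"of-on-average bound in the holomorphic analogue with $\Psi$ an Eisenstein series. For cuspidal $\Psi$ and fixed $\Lambda$, the best published estimate we know is
\begin{equation}\label{eq:nelson}
V(p,\Lambda)\ll_\eps p^{1/4+\eps},
\end{equation}
which is \cite[Theorem 1]{N}. The expected bound $p^\eps$ is proved conditionally in \cite[Theorem 3]{N}.

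\subsection{Main results}
Throughout, $p$ is a sufficiently large prime, and implied constants may depend on $\Psi$ and on anything declared fixed.

\begin{theorem}\label{thm:bound}
Fix $\Lambda>1/4$. Then
\begin{equation}\label{eq:bound}
V^*(p,\Lambda)\ll\log p ,
\end{equation}
and consequently $V(p,\Lambda)\ll(\log p)^2$. If $L(\Psi,\frac12)\ne0$ and $\Lambda$ is large enough in terms of $\Psi$, then $V^*(p,\Lambda)\gg1$.
\end{theorem}

Thus only $O(p^{2\alpha}(\log p)^2)$ of the forms with $\nu_\varphi\le\Lambda$ have $|\mu_\varphi(\Psi)|>p^{-\alpha}$. This extends the range $2\alpha+\beta<3/4$ of \cite[Theorem 2]{N} to $2\alpha+\beta<1$.

The upper bound is a special case of a formula with a main term.

\begin{theorem}\label{thm:asymp}
There is a constant $c_\Psi\ge0$, positive exactly when $L(\Psi,\frac12)\ne0$, such that
\begin{equation}\label{eq:asymp}
\sum_\varphi e^{-\nu_\varphi/\Lambda}\,v_\varphi
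=\Gamma(\tfrac32)\,c_\Psi\,\Lambda^{1/2}\bigl(1+O(p^{-3/4})\bigr)+O(\log p\,\log\Lambda)
\end{equation}
uniformly in $p$ and $\Lambda\ge2$. Moreover, for fixed $\eps>0$ and $p\to\infty$,
\begin{equation}\label{eq:sharp}
V^*(p,\Lambda)=(c_\Psi+o(1))\,\Lambda^{1/2}
\qquad\text{whenever }\Lambda\ge(\log p)^{2+\eps}.
\end{equation}
\end{theorem}

The constant $c_\Psi$ is given in \S\ref{sec:completion}. For most primes the error term is much smaller.

\begin{theorem}\label{thm:almost}
Fix $B>1$. Outside a set of primes having $O(P(\log P)^{-B})$ elements up to $P$, one may replace $\log p$ by $\log\log p$ in \eqref{eq:bound}, \eqref{eq:asymp} and \eqref{eq:sharp}.
\end{theorem}

\subsection{Application to triple product $L$-functions}
For bounded eigenvalue, the formula of Watson and Ichino \cite{Wa,Ic}, with the local factor at $p$ computed as in \cite[\S4]{N11}, reads
\[
|\mu_\varphi(\Psi)|^2\asymp\frac{L(\varphi\otimes\varphi\otimes\Psi,\frac12)}{p\,L(\ad\varphi,1)^2}.
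\]
Theorem \ref{thm:bound} and \eqref{eq:HL} therefore give the following.

\begin{theorem}
For fixed $\Lambda>1/4$,
\[
\sum_{\nu_\varphi\le\Lambda}\frac{L(\varphi\otimes\varphi\otimes\Psi,\frac12)}{L(\ad\varphi,1)}\ll p\log p,
\qquad
\sum_{\nu_\varphi\le\Lambda}L(\varphi\otimes\varphi\otimes\Psi,\tfrac12)\ll_\eps p^{1+\eps}.
\]
If $L(\Psi,\frac12)\neq0$ and $\Lambda$ is large enough, then the first sum is $\gg p$ and the second is $p^{1+o(1)}$.
\end{theorem}

\subsection{Application to quadratic twists}
Let $\chi_d$ be the quadratic character attached to a fundamental discriminant $d$. The symbol $\sum^\flat$ restricts a sum to those $n$ for which $pn$ is a fundamental discriminant.

\begin{theorem}\label{thm:quad}
We have
\begin{equation}\label{eq:quad}
\sideset{}{^\flat}\sum_{|n|<p}\frac{L(\Psi\otimes\chi_{pn},\frac12)}{|pn|^{1/2}}\ll1,
\end{equation}
and $\sum^\flat_{|n|\le N}L(\Psi\otimes\chi_{pn},\frac12)\ll N+(pN)^{1/2}$ for every $N\ge1$.
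\end{theorem}

The case $N\ge p$ is in \cite[Theorem 5]{N}. In \cite[Theorem 6]{N}, the bound \eqref{eq:quad} with $p^{o(1)}$ on the right is deduced from the conjectured variance bound. That implication has a two-sided form with no loss.

\begin{theorem}\label{thm:converse}
Suppose that $L(\Psi,\frac12)\ne0$, and fix $\Lambda$ large enough. Then
\[
V^*(p,\Lambda)\asymp1+\sideset{}{^\flat}\sum_{|n|<p}\frac{L(\Psi\otimes\chi_{pn},\frac12)}{|pn|^{1/2}}\log\frac p{|n|}.
\]
\end{theorem}

\begin{remark*}
We expect $V^*(p,\Lambda)$ to converge as $p\to\infty$ for each fixed $\Lambda$. We prove neither this nor boundedness. By Theorem \ref{thm:converse}, boundedness amounts to inserting the factor $\log(p/|n|)$ into \eqref{eq:quad}.
\end{remark*}

\subsection{Method}
We start from Nelson's identity, which expresses $\mu_\varphi(\Psi)$ through the inner product of $\varphi$ with $\bar\theta h^\sharp$. Here $h^\sharp$ is a form of weight $1/2$ with coefficients $b(pn)$. We add two steps.

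The first controls $h^\sharp$ near the cusp. By the Shimura relation, a coefficient $b(d)$ with $p\mid d$ reappears in about $p/|d|^{1/2}$ coefficients $b(dk^2)$ with $|dk^2|\le p^2$. The mean square of the latter is bounded by the norm of $h^\sharp$. This replaces the subconvex bound used in \cite{N}. Lengthening a family of discriminants by squares is the device of X.~Li \cite{Li}, with an antecedent in Heath-Brown \cite{HB}. The use of Hecke relations to bound mass in a cusp goes back to Soundararajan \cite{So}.

The second step produces the main term. The raising operator annihilates $\bar\theta$. Applying it $A$ times to $\bar\theta h^\sharp$ therefore acts only on $h^\sharp$, while on the spectral side it widens the window to $\nu_\varphi\lesssim A$. We show, uniformly in $p$, that the mass of the raised form equidistributes when tested against $|\theta|^2$. For a fixed form, equidistribution under raising was studied by Reznikov \cite{Re}. We combine a three-term recurrence in $A$ with a version of Nelson's expansion of $|\theta|^2$ \cite{Nth}, which also supplies the main terms in \cite{NQV}.

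\section{Division of the proof}
Here we record what we take from the literature, state three estimates, and deduce from them Theorems \ref{thm:asymp} and \ref{thm:almost} and the upper bounds in Theorem \ref{thm:bound}.

\subsection{Conventions}
Write $z=x+iy$, $e(z)=e^{2\pi iz}$, $\Gamma=\SL_2(\Z)$ and $\htt(z)=\max_{\gamma\in\Gamma}\Im\gamma z$. Let $\Gamma^0(p)\le\Gamma$ consist of the matrices whose upper right entry is divisible by $p$. If $F$ is invariant under a congruence subgroup $\Gamma'$, put
\[
\int F:=\frac1{[\PSL_2(\Z):\overline{\Gamma'}]}\int_{\Gamma'\backslash\HH}F\,\frac{dx\,dy}{y^2}.
\]
This is independent of $\Gamma'$ and invariant under $\GL_2^+(\Q)$. It defines $\langle\,,\rangle$ and $\|\cdot\|$.

We give $\varphi$ the first Fourier term $2y^{1/2}K_{it_\varphi}(2\pi y)e(x)$. The Rankin--Selberg method then yields
\begin{equation}\label{eq:RS}
\langle\varphi,\varphi\rangle=\frac{2p}{p+1}\,\frac{L(\ad\varphi,1)}{\cosh\pi t_\varphi}.
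\end{equation}
By Selberg's bound, $t_\varphi^2\ge-1/16$.

Let $\lambda(n)$ be the Hecke eigenvalues of $\Psi$ and $\frac14+4r^2$ its Laplace eigenvalue; $r$ is real. We use the exponent $\vartheta=7/64$ of Kim--Sarnak \cite{Ki} towards the Ramanujan conjecture.

\subsection{The form of half-integral weight}
By \cite{KS} and \cite[Theorem 4 and (5.17)]{DIT}, there is a nonzero cusp form
\[
h(z)=\sum_{\substack{n\neq0\\ n\equiv0,1\ (4)}}\frac{b(n)}{|n|^{1/2}}W(ny)e(nx),
\qquad W(u)=W_{\sgn(u)/4,\,ir}(4\pi|u|),
\]
of weight $1/2$ on $\Gamma_0(4)$ with the following properties. For every fundamental discriminant $d$ (including $d=1$) and every $k\ge1$,
\begin{gather}
|b(d)|^2\asymp L(\Psi\otimes\chi_d,\tfrac12),\label{eq:wald}\\
b(dk^2)=b(d)a_d(k),\qquad a_d(k):=\sum_{m\mid k}\frac{\mu(m)\chi_d(m)}{m^{1/2}}\lambda(k/m).\label{eq:shimura}
\end{gather}
Set $b(n)=0$ unless $n$ is a nonzero discriminant. For every such discriminant, \eqref{eq:shimura} implies
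\begin{gather}
b(p^2n)+p^{-1/2}\qr npb(n)+b(n/p^2)=\lambda(p)b(n),\label{eq:heckep}\\
b(n)=\lambda(2)b(4n)-b(16n).\label{eq:hecke2}
\end{gather}

\subsection{Two identities of Nelson}
Put
\[
\theta(z):=y^{1/4}\sum_{m\in\Z}e(m^2z),\qquad
h^\sharp(z):=p^{-1/2}\sum_{a\ (p)}h\Bigl(\frac{z+pa}{p^2}\Bigr).
\]
It is shown in \cite[\S4]{N}, using only the modularity of $h$, that
\begin{equation}\label{eq:N1}
\|h^\sharp\|=\|h\|.
\end{equation}
The theta lift of $\Psi$ is a multiple of $h$, nonzero exactly when $L(\Psi,\frac12)\ne0$. The last display of \cite[\S5.3]{N} therefore gives
\begin{equation}\label{eq:N2}
|\langle\Psi\varphi,\varphi\rangle|^2=2\kappa\,|\langle\theta(z)\varphi(4z/p),h^\sharp(z)\rangle|^2,
\end{equation}
where $\kappa\ge0$ is independent of $p$ and $\varphi$, and is positive exactly when $L(\Psi,\frac12)\ne0$. At our precision it matters that the left side is not divided by $\langle\varphi,\varphi\rangle^2$.

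\subsection{Vector-valued forms}
For an asymptotic formula we must remove the level $4$ from \eqref{eq:N2}. Define column vectors $\Theta=(\theta_0,\theta_1)^t$ and $H=(h_0,h_1)^t$ by
\[
\theta_\mu(z):=y^{1/4}\sum_{m\equiv\mu\,(2)}e\Bigl(\frac{m^2z}4\Bigr),\qquad
h_\mu(z):=\sum_{n\equiv\mu\,(4)}\frac{b(n)}{|n|^{1/2}}W\Bigl(\frac{ny}4\Bigr)e\Bigl(\frac{nx}4\Bigr).
\]
For $F\in\{\Theta,H\}$ let $F^\sharp(z):=p^{-1/2}\sum_{a\,(p)}F((z+4pa)/p^2)$. Then $\Theta^\sharp=\Theta$, and the components of $H^\sharp$ are
\begin{equation}\label{eq:Hsharp}
h^\sharp_\mu(z)=\sum_{pn\equiv\mu\,(4)}\frac{b(pn)}{|n|^{1/2}}W\Bigl(\frac{ny}{4p}\Bigr)e\Bigl(\frac{nx}{4p}\Bigr).
\end{equation}
With $*$ denoting the conjugate transpose, set
\[
G:=\Theta^*H^\sharp,\qquad G_1:=\Theta^*H .
\]
By \S\ref{sec:transform}, $G$ is invariant under $\Gamma^0(p)$ and $G_1$ under $\Gamma$.

We have $\theta(z/4)=2^{-1/2}(\theta_0+\theta_1)(z)$ and $h^\sharp(z/4)=(h_0^\sharp+h_1^\sharp)(z)$. The shift $z\mapsto z+p$ multiplies $\theta_\mu$, $h_\mu$ and $h_\mu^\sharp$ by $i^{p\mu}$, and fixes $\varphi(z/p)$. Hence the terms of mixed index drop out of \eqref{eq:N1} and \eqref{eq:N2}, which become
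\begin{equation}\label{eq:seesaw}
\|H^\sharp\|=\|H\|,\qquad
|\langle\Psi\varphi,\varphi\rangle|^2=\kappa\,|\langle G(z),\varphi(z/p)\rangle|^2 .
\end{equation}

\subsection{The mass near the cusp}
The error terms are governed by
\[
E(p):=1+\sum_{0<|n|<p}\frac{|b(pn)|^2}{|pn|^{1/2}}.
\]
In \S\ref{sec:squares} we prove that, for a suitable constant $C$ and all $P,Y\ge2$,
\begin{equation}\label{eq:claimA}
E(p)\ll\log p,\qquad \#\{p\le P:E(p)>C\log Y\}\ll P/Y .
\end{equation}

\subsection{Raising the weight}\label{sec:raising}
In weight $k$ let $X_\pm:=\pm iy\partial_x+y\partial_y\pm k/2$ be the Maass operators. They change the weight by $\pm2$, commute with the action of $\SL_2(\R)$, and obey the Leibniz rule. Also $X_+\bar f=\overline{X_-f}$, and $X_+$ is adjoint to $-X_-$. In weight $0$ we have $X_-X_+=\Delta:=y^2(\partial_x^2+\partial_y^2)$.

Put $\alpha_A:=(A+\frac34)^2+r^2$. If $f$ has weight $1/2$ and the same Laplace eigenvalue as $h$, let $f^{[A]}:=(\alpha_0\cdots\alpha_{A-1})^{-1/2}X_+^Af$. The standard commutation relations give
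\begin{equation}\label{eq:ladder}
X_+f^{[A]}=\alpha_A^{1/2}f^{[A+1]},\qquad X_-f^{[A+1]}=-\alpha_A^{1/2}f^{[A]}\qquad(A\ge0).
\end{equation}
Write $H_A:=(H^\sharp)^{[A]}$ and $N_A:=\|\Theta^*H_A\|^2$. By adjointness and \eqref{eq:seesaw}, $\|H_A\|=\|H\|$. Since $y^{-1/4}\Theta$ is holomorphic, $X_+\Theta^*=0$, and so
\begin{equation}\label{eq:raiseG}
\|X_+^AG\|^2=\alpha_0\cdots\alpha_{A-1}\,N_A .
\end{equation}
In \S\ref{sec:basic} we prove that
\begin{equation}\label{eq:claimB}
N_A=\|H\|^2+O\bigl(E(p)A^{-1/2}\log A\bigr)\qquad(A\ge2).
\end{equation}

\subsection{The spectral side}
For integers $A\ge0$ define
\[
\omega_A(t):=\prod_{j\ge A}\Bigl(1+\frac{t^2}{(j+\frac12)^2}\Bigr)^{-1},\qquad
\Sigma_A:=\sum_\varphi\omega_A(t_\varphi)v_\varphi,\qquad
\beta_A:=\prod_{0\le j<A}\frac{\alpha_j}{(j+\frac12)^2}.
\]
In \S\ref{sec:spectral} we expand the left side of \eqref{eq:raiseG} spectrally and find that, uniformly in $A\ge0$,
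\begin{equation}\label{eq:claimC}
\Sigma_A=\frac{\kappa(p+1)}{2p}\,\beta_A\bigl(N_A+O(p^{-3/4})\bigr).
\end{equation}

\subsection{Completion of the proof}\label{sec:completion}
By Stirling's formula,
\[
\beta_A=\frac{\pi\,|\Gamma(A+\frac34+ir)|^2}{|\Gamma(\frac34+ir)|^2\,\Gamma(A+\frac12)^2}
=\frac{\pi A^{1/2}}{|\Gamma(\frac34+ir)|^2}\bigl(1+O(A^{-1})\bigr).
\]
Put $c_\Psi:=\pi^{1/2}\kappa\|H\|^2/|\Gamma(\frac34+ir)|^2$. Then \eqref{eq:claimB} and \eqref{eq:claimC} give
\begin{equation}\label{eq:SigmaA}
\Sigma_A=\Gamma(\tfrac32)c_\Psi A^{1/2}\bigl(1+O(p^{-3/4})\bigr)+O(E(p)\log A)\qquad(A\ge2).
\end{equation}

Let $\Lambda\ge2$ and $A=\lceil\Lambda\rceil$. We claim that for real $t^2\ge-1/16$,
\begin{equation}\label{eq:gauss}
\omega_A(t)-e^{-(1/4+t^2)/\Lambda}\ll A^{-1}\omega_{2A}(t).
\end{equation}
If $t^2\le1$, both terms on the left are $1+O(1/A)$, and $\omega_{2A}(t)\gg1$. Suppose $t^2>1$. We have $\frac1{A+1}\le\sum_{j\ge A}(j+\frac12)^{-2}\le\frac1A$ and $u-u^2\le\log(1+u)\le u$ for $u\geq 0$. Hence
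\[
0\le\frac{1/4+t^2}\Lambda+\log\omega_A(t)\ll\frac1A\Bigl(1+\frac{t^2}A\Bigr)^2 .
\]
So the left side of \eqref{eq:gauss} is $\ll A^{-1}(1+t^2/A)^2\omega_A(t)$. The claim follows because
\[
\omega_{2A}(t)/\omega_A(t)\ge(1+t^2/4A^2)^A\gg(1+t^2/A)^2 .
\]

Using \eqref{eq:SigmaA} at $A$ and at $2A$, we conclude that
\begin{equation}\label{eq:master}
\sum_\varphi e^{-\nu_\varphi/\Lambda}v_\varphi
=\Gamma(\tfrac32)c_\Psi\Lambda^{1/2}\bigl(1+O(p^{-3/4})\bigr)+O(E(p)\log\Lambda).
\end{equation}
With \eqref{eq:claimA}, this gives \eqref{eq:asymp}. Positivity then gives \eqref{eq:bound}, and \eqref{eq:HL} gives the bound for $V(p,\Lambda)$.

Next take any sequence of pairs $(p,\Lambda)$ along which $p$ and $\Lambda^{1/2}/(E(p)\log\Lambda)$ tend to infinity. By \eqref{eq:master}, the Laplace transform of the positive measure $\Lambda^{-1/2}\sum_\varphi v_\varphi\delta_{\nu_\varphi/\Lambda}$ tends to $\Gamma(\frac32)c_\Psi s^{-1/2}$ at each $s>0$. This limit is the transform of $c_\Psi\,d(x^{1/2})$. By the continuity theorem \cite[XIII.1, Theorem 2a]{Fe}, the mass of $[0,1]$ tends to $c_\Psi$. This proves \eqref{eq:sharp}.

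Finally, take $Y=(\log P)^B$ in \eqref{eq:claimA} and discard the primes below $P^{1/2}$. For a suitable $C_B$, this shows that only $O(P(\log P)^{-B})$ primes $p\le P$ have $E(p)>C_B\log\log p$. For all other primes the preceding arguments give Theorem \ref{thm:almost}.

\section{Preliminaries}

\subsection{Transformation laws}\label{sec:transform}
Both $F=\Theta$ and $F=H$ satisfy
\[
F(z+1)=\begin{pmatrix}1&0\\0&i\end{pmatrix}F(z),\qquad
F(-1/z)=\Bigl(\frac z{|z|}\Bigr)^{1/2}\frac{e(-1/8)}{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix}F(z).
\]
For $\Theta$ this is Poisson summation. For $H$ it restates the expansions of $h$ at the cusps $0$ and $1/2$; see \cite[\S3.3.4]{N} or \cite[\S11]{LR}. Thus for $\gamma\in\Gamma$ with bottom row $(c,d)$,
\[
F(\gamma z)=j(\gamma,z)\rho(\gamma)F(z),\qquad j(\gamma,z):=\Bigl(\frac{cz+d}{|cz+d|}\Bigr)^{1/2}.
\]
Here $\rho(\gamma)$ is a unitary matrix with entries in $K:=\Q(e(1/8))$, the same for both choices of $F$.

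Let $S=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Let $H'$ be defined like $H$, with $b(n)$ replaced by
\[
b'(n):=\qr npb(n)+p^{1/2}b(n/p^2).
\]

\begin{lemma*}
We have $H^\sharp(\gamma z)=j(\gamma,z)\rho(\gamma)H^\sharp(z)$ for $\gamma\in\Gamma^0(p)$, and $H^\sharp(-1/z)=j(S,z)\rho(S)H'(z)$.
\end{lemma*}

\begin{proof}
We determine the multipliers by testing on $\Theta^\sharp=\Theta$. The numbers $e(a/p)$ with $0<a<p$ are linearly independent over $K$.

Put $M_a:=\left(\begin{smallmatrix}1&4pa\\0&p^2\end{smallmatrix}\right)$. Right multiplication by $\gamma\in\Gamma^0(p)$ permutes the cosets $\Gamma M_a$, $a$ mod $p$. So there are matrices $C_a$ over $K$, independent of $F$, with
\[
F^\sharp(\gamma z)=j(\gamma,z)\,p^{-1/2}\sum_{a\,(p)}C_aF(M_az).
\]
Put $D_a:=C_a-\rho(\gamma)$. Taking $F=\Theta$ gives $\sum_aD_a\Theta(M_az)=0$. The terms $m=1$ and $m=p+1$ of the theta series show that $\sum_aD_ae(a/p)=0$, so the $D_a$ are all equal. The terms $m=0$ and $m=p$ show that $\sum_aD_a=0$. Hence every $D_a$ vanishes, which is the first assertion.

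For $p\nmid a$, choose $a'$ with $16aa'\equiv-1\pmod p$. Then
\[
M_a(-1/z)=\gamma_a(z+4a'/p),\qquad\gamma_a=\begin{pmatrix}4a&*\\p&-4a'\end{pmatrix}\in\Gamma .
\]
Also $M_0(-1/z)=S(p^2z)$. So there are matrices $C_a'$ over $K$, independent of $F$, with
\[
F^\sharp(-1/z)=j(S,z)\rho(S)\,p^{-1/2}\Bigl(F(p^2z)+\sum_{0<a<p}C'_aF(z+4a/p)\Bigr).
\]
For $F=\Theta$, the terms $m=1$ and $m=p+1$ give $\sum_aC'_ae(a/p)=p^{1/2}I$. Gauss's evaluation is $\sum_a\qr ape(a/p)=\eps_pp^{1/2}$ with $\eps_p\in\{1,i\}$. Linear independence forces $C'_a=\eps_p^{-1}\qr apI$. Inserting the Fourier series of $H$ gives the second assertion.
\end{proof}

In particular $G$ and $|H_A|^2$ are invariant under $\Gamma^0(p)$, and $G(-1/z)=\Theta(z)^*H'(z)$.

\subsection{Mean squares}
We recall from \cite[\S4]{N} the bounds
\begin{equation}\label{eq:meansq}
\sum_{|n|\le X}|b(pn)|^2\ll X\quad(X\ge p),\qquad
\sum_{|n|\le X}|b(n)|^2\ll X\quad(X>0).
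\end{equation}
Indeed, the strip $0\le x<p$, $y\ge p/X$ covers each point of $\Gamma^0(p)\backslash\HH$ at most $O(X/p)$ times \cite[Lemma 2.10]{Iw}. Integrating $|H^\sharp|^2$ over it and using \eqref{eq:Hsharp} gives
\[
X\|H^\sharp\|^2\gg\sum_n|b(pn)|^2\int_{|n|/4X}^\infty|W(u\sgn n)|^2\,\frac{du}{u^2}.
\]
The first bound follows from \eqref{eq:seesaw}. The second is the same argument for $H$.

\section{Multiplying discriminants by squares}\label{sec:squares}
We now prove \eqref{eq:claimA} and Theorem \ref{thm:quad}.

\subsection{A uniform Rankin--Selberg estimate}
Put $M_d(X):=\sum_{k\le X}a_d(k)^2$.

\begin{lemma*}
We have $M_d(X)\asymp X$, uniformly in $X\ge1$ and in the fundamental discriminant $d$.
\end{lemma*}

\begin{proof}
The function $a_d$ is real and multiplicative. For a prime $\ell$ and $j\geq1$,
\[
a_d(\ell^j)=\lambda(\ell^j)-\chi_d(\ell)\ell^{-1/2}\lambda(\ell^{j-1}).
\]
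Let $\xi^{\pm1}$ be the Satake parameters of $\Psi$ at $\ell$, so that $|\xi|^{\pm1}\le\ell^\vartheta$. Put
\[
P_\ell(x):=\sum_{j\ge0}\lambda(\ell^j)^2x^j=\frac{1+x}{(1-\xi^2x)(1-x)(1-\xi^{-2}x)},\qquad
P_{\ell,d}(x):=\sum_{j\ge0}a_d(\ell^j)^2x^j .
\]
Give a power series $\sum c_jx^j$ the submultiplicative norm $\sum|c_j|\ell^{-3j/4}$. Then $1/P_\ell$ has norm $O(1)$, while $P_{\ell,d}-P_\ell$ has norm
\[
\ll\ell^{-1/2}\sum_{j\ge1}(j+1)^2\ell^{(2\vartheta-3/4)j}\ll\ell^{-33/32}.
\]
Hence $a_d^2=\lambda^2*g_d$ with $\sum_m|g_d(m)|m^{-3/4}\ll1$, uniformly in $d$.

The Rankin--Selberg theorem gives $\sum_{k\le X}\lambda(k)^2=cX+O(X^{3/4})$ for all $X>0$, with $c>0$. Therefore
\[
M_d(X)=cX\prod_\ell\frac{P_{\ell,d}(1/\ell)}{P_\ell(1/\ell)}+O(X^{3/4}).
\]
Each factor is $1+O(\ell^{-33/32})$ and is at least $1/P_\ell(1/\ell)$. So the product is $\asymp1$, uniformly in $d$. This proves the upper bound for all $X\ge1$ and the lower bound for large $X$. For the remaining $X$, use $M_d(X)\ge a_d(1)^2=1$.
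\end{proof}

\subsection{Every prime}
In this subsection $d$ runs over fundamental discriminants with $p\mid d$ and $|d|<p^2$. The integers $dk^2$ with $k\le p/|d|^{1/2}$ are distinct multiples of $p$, of absolute value at most $p^2$. By \eqref{eq:shimura} and \eqref{eq:meansq},
\[
\sum_d|b(d)|^2M_d(p/|d|^{1/2})\le\sum_{|n|\le p}|b(pn)|^2\ll p .
\]
The lower bound of the lemma now gives
\begin{equation}\label{eq:fund}
\sum_d\frac{|b(d)|^2}{|d|^{1/2}}\ll1 .
\end{equation}
Conversely, a discriminant $pn$ with $0<|n|<p$ is divisible by $p$ exactly once, so it has the form $dk^2$ with $d$ as above. The upper bound of the lemma and \eqref{eq:fund} give
\begin{equation}\label{eq:short}
\sum_{|n|\le N}|b(pn)|^2=\sum_d|b(d)|^2M_d\bigl((pN/|d|)^{1/2}\bigr)\ll(pN)^{1/2}\qquad(N<p).
\end{equation}
Theorem \ref{thm:quad} follows from \eqref{eq:wald}, \eqref{eq:meansq}, \eqref{eq:fund} and \eqref{eq:short}.

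By partial summation, $\sum_{k\le X}a_d(k)^2/k\asymp1+\log X$ for $X\geq1$. Together with \eqref{eq:fund}, this yields
\begin{equation}\label{eq:Eexact}
E(p)\asymp1+\sum_d\frac{|b(d)|^2}{|d|^{1/2}}\log\frac{p^2}{|d|}\ll\log p .
\end{equation}

\subsection{Almost every prime}
Let $E(p,Y)$ be the contribution to $E(p)$ of the terms with $0<|n|\le p/Y^2$. By \eqref{eq:short}, each dyadic range of $n$ contributes $O(1)$, so
\[
E(p)\le E(p,Y)+O(\log Y).
\]
For $Y\ge2$, a nonzero integer of absolute value at most $4P^2/Y^2$ has at most one prime factor exceeding $P$. By \eqref{eq:meansq},
\[
\sum_{P<p\le2P}E(p,Y)\le\sum_{0<|m|\le4P^2/Y^2}\frac{|b(m)|^2}{|m|^{1/2}}\ll\frac PY .
\]
Thus $E(p,Y)\le1$ for all but $O(P/Y)$ primes in $(P,2P]$. Summing over dyadic ranges completes the proof of \eqref{eq:claimA}.

\section{The basic asymptotic}\label{sec:basic}
This section proves \eqref{eq:claimB}.

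\subsection{A recurrence}\label{sec:rec}
Let $f,g$ be eigenfunctions of weight $1/2$ as in \S\ref{sec:raising}, not necessarily modular. Put $u_A:=f^{[A]}\overline{g^{[A]}}$. By \eqref{eq:ladder}, for $A\ge1$,
\[
X_+u_A=\alpha_A^{1/2}f^{[A+1]}\overline{g^{[A]}}-\alpha_{A-1}^{1/2}f^{[A]}\overline{g^{[A-1]}}.
\]
Applying $X_-$ gives
\begin{equation}\label{eq:wave}
\Delta u_A=\alpha_A(u_{A+1}-u_A)-\alpha_{A-1}(u_A-u_{A-1}).
\end{equation}
Integrating $u_A$ against an eigenfunction of $\Delta$ therefore produces a solution of
\begin{equation}\label{eq:rec}
\alpha_A(x_{A+1}-x_A)-\alpha_{A-1}(x_A-x_{A-1})=-(\tfrac14+t^2)x_A\qquad(A\ge1).
\end{equation}

\begin{lemma*}
Let $t\in\mathbb C$ with $|\Im t|\le1$, and let $B\ge(2+|t|^2)^3$ be an integer. For $A\ge B$, every solution of \eqref{eq:rec} satisfies
\[
x_A\ll B^2A^{-1/2+|\Im t|}\bigl(1+\min(\log A,|t|^{-1})\bigr)\bigl(|x_B|+|x_{B+1}|\bigr).
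\]
\end{lemma*}

\begin{proof}
Put $\tau:=2+|t|^2$, $y_A:=\alpha_A(x_{A+1}-x_A)/A$ and $\mathbf v_A:=(x_A,y_A)^t$. The recurrence reads
\[
x_{A+1}=x_A+\frac A{\alpha_A}y_A,\qquad y_{A+1}=\frac{Ay_A-(\frac14+t^2)x_{A+1}}{A+1}.
\]
For $A\ge B$ this takes the form
\[
\mathbf v_{A+1}=\bigl((1+1/A)^M+D_A\bigr)\mathbf v_A,\qquad
M:=\begin{pmatrix}0&1\\-\frac14-t^2&-1\end{pmatrix},\qquad D_A\ll\frac{\tau^2}{A^2}.
\]
Iterating,
\[
\mathbf v_A=(A/B)^M\mathbf v_B+\sum_{B\le j<A}\bigl(A/(j+1)\bigr)^MD_j\mathbf v_j .
\]

Put $\delta:=\frac12-|\Im t|$ and $q(u):=1+\min(u,|t|^{-1})$. Since $(M+\frac12)^2=-t^2$, we have for $u\ge0$
\[
e^{uM}=e^{-u/2}\Bigl(\cos tu+\frac{\sin tu}t\,(M+\tfrac12)\Bigr)\ll\tau e^{-\delta u}q(u).
\]
As $q$ is nondecreasing, the numbers $w_A:=|\mathbf v_A|(A/B)^\delta/q(\log(A/B))$ satisfy
\[
w_A\ll\tau|\mathbf v_B|+\tau^3\sum_{B\le j<A}\frac{1+\log(j/B)}{j^2}\,w_j .
\]
The coefficients of the $w_j$ sum to $O(\tau^3/B)=O(1)$. The discrete Gronwall inequality gives $w_A\ll\tau|\mathbf v_B|\ll\tau B(|x_B|+|x_{B+1}|)$. Finally $\tau B^{1+\delta}\le B^2$.
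\end{proof}

\subsection{A first bound for the raised forms}
We show that
\begin{equation}\label{eq:apriori}
\int\htt^{1/2}|H_A|^2\ll(A+1)^{1/2}E(p)\qquad(A\ge0).
\end{equation}
The operation $f\mapsto f^{[A]}$ sends $W(\xi y)e(\xi x)$ to $W_A(\xi y)e(\xi x)$, for a function $W_A$ independent of $\xi\neq0$. Each $(u\partial_u)^jW_A$ decays exponentially at infinity and is $O_{A,j,\eps}(|u|^{1/2-\eps})$ near $0$. By \eqref{eq:wave} and integration by parts, the integrals $\int_\R|W_A(u)|^2|u|^{s-2}du$ with $s>0$ satisfy \eqref{eq:rec} for $\frac12+it=s$. The lemma shows that they are $O((A+1)^{1/2})$ for $s=\frac12$ and $s=\frac32$. Hence
\[
\int_{|u|\ge U}|W_A(u)|^2|u|^{-3/2}\,du\ll\frac{(A+1)^{1/2}}{1+U}\qquad(U>0).
\]

Let $\mathcal D$ be the standard fundamental domain for $\Gamma$, on which $\htt(z)=y\ge\sqrt3/2$. The translates $\mathcal D+a$ with $0\le a<p$, together with $S\mathcal D$, form a fundamental domain for $\Gamma^0(p)$. Enlarge $\mathcal D$ to the strip $|x|\le\frac12$, $y\ge\frac12$, and apply Parseval's identity in $x$. On the translates use \eqref{eq:Hsharp}, and on $S\mathcal D$ use the lemma of \S\ref{sec:transform}. The left side of \eqref{eq:apriori} is then
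\[
\ll(A+1)^{1/2}\Bigl(\sum_{n\neq0}\frac{|b(pn)|^2}{|pn|^{1/2}(1+|n|/p)}+\frac1p\sum_{n\neq0}\frac{|b'(n)|^2}{|n|^{3/2}}\Bigr).
\]
The terms $|n|<p$ of the first sum contribute at most $E(p)$. By \eqref{eq:meansq}, everything else in the parentheses is $O(1)$. This proves \eqref{eq:apriori}.

\subsection{The matrix $\Theta\Theta^*$}\label{sec:theta}
We begin with the Poisson summation of \cite{Nth}. In the double series for $\theta_\mu\bar\theta_\nu$, with indices $m,n$, put $c=m-n$ and $v=(m+n)/2$. Then
\[
\theta_\mu\bar\theta_\nu=y^{1/2}\sum_{c\equiv\mu-\nu\,(2)}e^{-\pi yc^2/4}\sum_{v\in\nu+c/2+2\Z}e(cvx/2)\,e^{-\pi yv^2}.
\]
Poisson summation in $v$ shows that $\Theta\Theta^*=\Phi(z,0)$, where
\[
\Phi(z,u):=\frac12\sum_{c,d\in\Z}\sigma(c,d)\exp\Bigl(-\pi e^u\frac{|cz+d|^2}{4y}\Bigr),\qquad
\sigma(c,d)_{\mu\nu}:=1_{c\equiv\mu-\nu\,(2)}\,e\Bigl(-\frac{d(2\nu+c)}4\Bigr).
\]
The matrix-valued function $\sigma$ is periodic modulo $4$. It equals $I$ at the origin and has mean $I/4$. Define
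\[
\Omega(z,u):=e^{u/2}\Bigl(\Phi(z,u)-\frac{1+e^{-u}}2I\Bigr),
\]
so that $\Theta\Theta^*=I+\Omega(z,0)$.

\begin{lemma*}
The function $\Omega$ is $\Gamma(4)$-invariant in $z$ and satisfies $\Delta\Omega=(\partial_u^2-\frac14)\Omega$. Moreover,
\[
\Omega(z,u)\ll\min\bigl(\htt(z)^{1/2},\ \htt(z)e^{-|u|/2}\bigr),\qquad
\int_\R|\partial_u^j\Omega(z,u)|\,du\ll_j\htt(z)^{1/2}\quad(j\ge1).
\]
\end{lemma*}

\begin{proof}
Replacing $z$ by $\gamma z$, with $\gamma\in\Gamma$, replaces $\sigma$ by $(c,d)\mapsto\sigma((c,d)\gamma^{-1})$. This gives the invariance. Each term of $\Phi$ is a function of $e^{-u}\Im\gamma z$ for some $\gamma\in\Gamma$. It is therefore annihilated by $\Delta-\partial_u^2-\partial_u$, as are $1$ and $e^{-u}$. This gives the differential equation.

We prove the bounds for every bounded $\sigma$ of period $4$ with value $I$ at the origin and mean $I/4$. This class is stable under $\Gamma$, so we may assume $z\in\mathcal D$. By Poisson summation in $(c,d)$, replacing $u$ by $-u$ replaces $\sigma$ by
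\[
(c,d)\mapsto\frac14\sum_{c',d'\,(4)}\sigma(c',d')\,e\Bigl(\frac{cd'-dc'}4\Bigr),
\]
which lies in the same class. So we may also assume $u\ge0$.

The terms with $c\ne0$ then contribute $O_j(y^{1/2}e^{u/2}\exp(-e^u/4))$ to $\partial_u^j\Omega$. The rest of $\Omega$ equals
\[
-\tfrac12e^{-u/2}I+y^{1/2}g(u-\log y),\qquad g(w):=\tfrac12e^{w/2}\sum_{d\ne0}\sigma(0,d)\exp(-\pi e^wd^2/4).
\]
As $w\to+\infty$, the function $g$ and its derivatives decay faster than any exponential. As $w\to-\infty$, Poisson summation in $d$ shows the same for $g(w)+\frac12e^{w/2}I-g_0$, with $g_0$ a constant matrix. Thus $g(w)\ll\min(1,e^{-w/2})$, and $g^{(j)}$ is integrable for $j\ge1$. The bounds follow.
\end{proof}

For real $t$ put $Z(z,t):=\int_\R\Omega(z,u)e^{itu}du$. By the lemma,
\begin{equation}\label{eq:Z}
\Delta Z=-(\tfrac14+t^2)Z,\qquad Z\ll\htt(z),\qquad Z\ll_j\htt(z)^{1/2}|t|^{-j}\quad(j\ge1).
\end{equation}

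\subsection{Proof of \eqref{eq:claimB}}
Put $U_A:=H_AH_A^*$ and $I_A(t):=\int\tr(Z(\cdot,t)U_A)$. We have $N_A=\int\tr(\Theta\Theta^*U_A)$ and $\int\tr U_A=\|H\|^2$. Fourier inversion therefore gives
\begin{equation}\label{eq:inversion}
N_A-\|H\|^2=\frac1{2\pi}\int_\R I_A(t)\,dt .
\end{equation}
The entries of $U_A$ satisfy \eqref{eq:wave} and, with their derivatives, decay exponentially in the cusps. Since $Z$ is an eigenfunction of moderate growth, Green's formula shows that $I_A(t)$ satisfies \eqref{eq:rec}.

Fix a smooth function $\chi$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. We split \eqref{eq:inversion} using $1=\chi+(1-\chi)$.

\subsubsection{Large $t$}
Let $|t|\ge1$. By \eqref{eq:apriori} and \eqref{eq:Z},
\[
I_A(t)\ll(A+1)^{1/2}E(p)|t|^{-17}\qquad(A\geq0).
\]
Take $B=\lceil(2+t^2)^3\rceil\ll t^6$. If $A<B$, use this bound directly. If $A\ge B$, use it at $B$ and $B+1$ and apply the lemma of \S\ref{sec:rec}. In both cases,
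\[
I_A(t)\ll B^{5/2}A^{-1/2}E(p)|t|^{-17}\ll A^{-1/2}E(p)\,t^{-2}.
\]
So the part of \eqref{eq:inversion} containing $1-\chi$ is $O(A^{-1/2}E(p))$.

\subsubsection{Small $t$}
By \eqref{eq:rec}, we have $I_A=P_{A,0}I_0+P_{A,1}I_1$. Here $P_{A,0}$ and $P_{A,1}$ are the solutions with initial values $(1,0)$ and $(0,1)$; they are polynomials in $t$. The lemma of \S\ref{sec:rec}, with $B=12^3$, gives
\[
P_{A,k}(t)\ll A^{-1/2+|\Im t|}\bigl(1+\min(\log A,|t|^{-1})\bigr)\qquad(|\Re t|\le3,\ |\Im t|\le1).
\]
Fix $k\in\{0,1\}$, and put $\mathcal L:=\log A$ and $m:=\chi P_{A,k}$. Cauchy's estimate on discs of radius $1/(2\mathcal L)$ shows that, for real $t$,
\[
|m(t)|+\mathcal L^{-1}|m'(t)|\ll A^{-1/2}\frac{\mathcal L}{1+\mathcal L|t|}.
\]
Let $\hat m(u):=\int_\R m(t)e^{itu}dt$. By Cauchy--Schwarz with the weight $1+u^2/\mathcal L^2$, and then Plancherel,
\[
\int_\R|\hat m(u)|\,du\ll\mathcal L^{1/2}\Bigl(\int_\R\bigl(|m|^2+\mathcal L^{-2}|m'|^2\bigr)\,dt\Bigr)^{1/2}\ll A^{-1/2}\mathcal L .
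\]
The lemma of \S\ref{sec:theta} now gives
\[
\int_\R m(t)Z(z,t)\,dt=\int_\R\hat m(u)\Omega(z,u)\,du\ll A^{-1/2}\mathcal L\,\htt(z)^{1/2}.
\]
Integrating against $U_k$ and using \eqref{eq:apriori}, we obtain $\int_\R\chi P_{A,k}I_k\,dt\ll A^{-1/2}\mathcal L\,E(p)$. This completes the proof of \eqref{eq:claimB}.

\subsection{Level one}
The same argument applies with $H$ in place of $H^\sharp$. In the analogue of \eqref{eq:apriori} only $\mathcal D$ occurs, and $E(p)$ is replaced by the convergent series $\sum_n|b(n)|^2|n|^{-3/2}$. In particular,
\begin{equation}\label{eq:levelone}
\|X_+^AG_1\|^2\ll\alpha_0\cdots\alpha_{A-1}\qquad(A\ge0).
\end{equation}

\section{The spectral identity}\label{sec:spectral}
We now prove \eqref{eq:claimC}. The main point is that $G$ is almost entirely new.

\subsection{Two traces}
Let $e_0$ and $e_1$ be the orthogonal projections of $L^2(\Gamma^0(p)\backslash\HH)$ onto the functions $u(z)$ and $u(z/p)$, respectively, with $u\in L^2(\Gamma\backslash\HH)$. Write $T_pu(z):=p^{-1/2}\bigl(u(pz)+\sum_{a\,(p)}u((z+a)/p)\bigr)$.

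\begin{lemma*}
We have
\[
(e_0G)(z)=\frac{p^{1/2}\lambda(p)}{p+1}\,G_1(z),\qquad
(e_1G)(pz)=\frac{p^{1/2}}{p+1}\,(T_pG_1)(z).
\]
\end{lemma*}

\begin{proof}
Below, $(m,n)$ runs over pairs of integers with $n\neq0$ and $n\equiv m^2\pmod4$. Put
\[
\Xi(m,n;z):=y^{1/4}\,\overline{e(m^2z/4)}\,|n|^{-1/2}W(ny/4)\,e(nx/4).
\]
This has frequency $(n-m^2)/4$ in $x$, and $\Xi(pm,p^2n;z/p^2)=p^{-3/2}\Xi(m,n;z)$. The definitions and the lemma of \S\ref{sec:transform} give
\begin{gather*}
G_1(z)=\sum b(n)\Xi(m,n;z),\qquad G(-1/z)=\sum b'(n)\Xi(m,n;z),\\
G(z)=p\sum_{p\mid m,\ p\mid n}b(n)\Xi(m,n;z/p^2).
\end{gather*}
Summing $G(z+a)$ over $a$ mod $p$ selects the terms with $p^2\mid n$. Hence
\[
(p+1)(e_0G)(z)=\sum_{a\,(p)}G(z+a)+G(-1/z)=\sum\bigl(p^{1/2}b(p^2n)+b'(n)\bigr)\Xi(m,n;z).
\]
The first identity follows from \eqref{eq:heckep}.

The function $G(pz)$ is $\Gamma_0(p)$-invariant. Taking its trace to $\Gamma$ gives
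\begin{align*}
(p+1)(e_1G)(pz)&=G(pz)+\sum_{a\,(p)}G\Bigl(\frac{-p}{z+a}\Bigr)\\
&=p\sum_{n\equiv m^2\,(p)}\bigl(1_{p\mid m}\,b(n)+b'(n)\bigr)\Xi(m,n;z/p).
\end{align*}
When $n\equiv m^2\pmod p$, we have $\qr np=1_{p\nmid m}$, so the coefficient equals $b(n)+p^{1/2}b(n/p^2)$. The first summand contributes $\sum_aG_1((z+a)/p)$, and the second contributes $G_1(pz)$.
\end{proof}

\subsection{The old part}
Let $Q_A:=\prod_{0\le j<A}(-\Delta+j(j+1))$. This nonnegative operator equals $(-1)^AX_-^AX_+^A$ in weight $0$, and commutes with $e_0$, $e_1$ and $T_p$. The functions $G$ and $G_1$, with all their derivatives, decay exponentially in the cusps. So $\|X_+^AG\|=\|Q_A^{1/2}G\|$, and likewise for $G_1$.

Both $G$ and $G_1$ have integral zero, because $\Theta$ and $H$ have different Laplace eigenvalues. We may therefore work in the orthogonal complement of the constants, where $\|T_p\|\le2p^\vartheta$. There we have, for large $p$,
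\[
|\langle u(z),u'(z/p)\rangle|=\frac{p^{1/2}}{p+1}|\langle u,T_pu'\rangle|\le\tfrac12\|u\|\,\|u'\| .
\]
If $F=u(z)+u'(z/p)$, it follows that $\|u\|^2+\|u'\|^2\le2\|F\|^2$. Since $\|F\|^2=\langle e_0F,u(z)\rangle+\langle e_1F,u'(z/p)\rangle$, we deduce that
\[
\|F\|^2\le2\bigl(\|e_0F\|^2+\|e_1F\|^2\bigr).
\]
Let $G^{\mathrm{old}}$ be the projection of $G$ onto the space of such $F$. Apply the last inequality to $Q_A^{1/2}G^{\mathrm{old}}$. The lemma and \eqref{eq:levelone} give
\begin{equation}\label{eq:old}
\|Q_A^{1/2}G^{\mathrm{old}}\|^2\ll p^{2\vartheta-1}\|Q_A^{1/2}G_1\|^2\ll p^{-3/4}\alpha_0\cdots\alpha_{A-1}.
\end{equation}

\subsection{The new part}
At prime level the whole Eisenstein spectrum is old. By Atkin--Lehner theory, the functions $\varphi(z/p)$ thus form an orthogonal basis of $\ker e_0\cap\ker e_1$. By \eqref{eq:seesaw},
\[
\kappa\,\|Q_A^{1/2}(G-G^{\mathrm{old}})\|^2
=\sum_\varphi|\mu_\varphi(\Psi)|^2\,\langle\varphi,\varphi\rangle\prod_{0\le j<A}\bigl(t_\varphi^2+(j+\tfrac12)^2\bigr).
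\]
Insert \eqref{eq:RS} and the product formula $\cosh\pi t=1/\omega_0(t)$. The right side becomes
\[
\frac{2p}{p+1}\,\Sigma_A\prod_{0\le j<A}(j+\tfrac12)^2 .
\]
By \eqref{eq:raiseG} and \eqref{eq:old}, the left side is $\kappa\,\alpha_0\cdots\alpha_{A-1}(N_A+O(p^{-3/4}))$. This proves \eqref{eq:claimC}.

\section{The converse estimate}
Assume that $L(\Psi,\frac12)\ne0$, so that $\kappa$ and $c_\Psi$ are positive. By \eqref{eq:master}, $V^*(p,\Lambda)\ll E(p)$ for fixed $\Lambda$. We show that $V^*(p,\Lambda)\gg E(p)$ when the fixed $\Lambda$ is large. In view of \eqref{eq:wald} and \eqref{eq:Eexact}, this proves Theorem \ref{thm:converse} and the lower bound in Theorem \ref{thm:bound}.

For $y>1$ we have $|\theta_0|\gg y^{1/4}$ and $\theta_1\ll1$. Therefore
\[
y^{1/2}|h_0^\sharp|^2\ll|G|^2+|h_1^\sharp|^2\qquad(y>1).
\]
The strip $0\le x<p$, $y>1$ injects into $\Gamma^0(p)\backslash\HH$. Integrating over it and using \eqref{eq:Hsharp}, we obtain
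\[
\sum_{\substack{0<|n|\le16p\\4\mid n}}\frac{|b(pn)|^2}{|pn|^{1/2}}\ll N_0+1 .
\]
By \eqref{eq:hecke2}, the left side is $\gg E(p)-1$. By \eqref{eq:claimC}, $N_0\ll\Sigma_0+1$. Also $\omega_0(t)\ll\omega_A(t)$, uniformly for $A\geq0$ and $t^2\ge-1/16$. Hence, uniformly in $A$,
\begin{equation}\label{eq:Elower}
E(p)\ll\Sigma_A+1 .
\end{equation}

Inserting \eqref{eq:Elower} into the error term of \eqref{eq:SigmaA} gives $A^{1/2}\ll(\Sigma_A+1)\log A$. We may therefore fix $A$, depending only on $\Psi$, such that $\Sigma_A\ge1$ for all large $p$. For this $A$, \eqref{eq:Elower} gives $\Sigma_A\gg E(p)$.

Finally, $\omega_A(t_\varphi)\ll\omega_{A+1}(t_\varphi)/\nu_\varphi$, and $\Sigma_{A+1}\ll E(p)$ by \eqref{eq:SigmaA}. So the forms with $\nu_\varphi>\Lambda$ contribute $O(E(p)/\Lambda)$ to $\Sigma_A$. For large fixed $\Lambda$ this is at most $\Sigma_A/2$. Since $\omega_A\ll1$, we conclude that $V^*(p,\Lambda)\gg E(p)$.

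\end{document}
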